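\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{conclusion}[theorem]{Conclusion}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{discussion}[theorem]{Discussion}

\newcommand{\then}{{\underline{then}}}
\newcommand{\when}{{\underline{when}}}
\newcommand{\Then}{{\underline{Then}}}
\newcommand{\mn}{{\medskip\noindent}}
\newcommand{\sn}{{\smallskip\noindent}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\rest}{{\restriction}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Hom}{Hom}

\newenvironment{PROOF}[2][\proofname]
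   {\begin{proof}[#1]\renewcommand{\qedsymbol}{$\square_{\rm #2}$}}
   {\end{proof}}

\begin{document}

\title[Reflexive groups of every cardinality]{Reflexive abelian groups of
every infinite cardinality}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove in ZFC that every infinite cardinal is the cardinality of a
reflexive abelian group. In particular there are arbitrarily large
reflexive groups, as Shelah conjectured. If $\mu$ is the first measurable
cardinal and $\lambda\ge\mu$, the largest possible cardinality of the dual
of a reflexive group of cardinality $\lambda$ is $\lambda^{<\mu}$.
\end{abstract}

\maketitle
\numberwithin{equation}{section}
\setcounter{section}{-1}

\centerline{Annotated Contents}
\bigskip

\noindent
\S0 Introduction
\bigskip

\noindent
\S1 Arbitrarily large reflexive groups
\begin{enumerate}
\item[${{}}$] [We define a substitute for the direct sum which preserves
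reflexivity over any index set. It gives a reflexive group of cardinality
$\lambda^{\aleph_0}$ for every infinite $\lambda$.]
\end{enumerate}
\bigskip

\noindent
\S2 A reflexive group of each cardinality
\begin{enumerate}
\item[${{}}$] [We place the groups of \S1 on the levels of a tree and add
$\lambda$ branches. This handles the cardinals with
$2^{\aleph_0}\le\lambda<\lambda^{\aleph_0}$.]
\end{enumerate}
\bigskip

\noindent
\S3 The cardinality of the dual
\begin{enumerate}
\item[${{}}$] [We find the optimal bound on $|G^*|$ for reflexive $G$ above
the first measurable. Under GCH we list all the possible pairs
$(|G|,|G^*|)$ of uncountable cardinals.]
\end{enumerate}

\section{Introduction}

All groups are abelian, and we work in ZFC.

\begin{definition}
\label{0.1}
Let $G$ be a group.
\begin{enumerate}
\item[(a)] $G^*=\Hom(G,\bbZ)$ is its dual; the members of $G^*$ are called
functionals on $G$.
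\item[(b)] $G$ is reflexive \when\ the map $G\to G^{**}$ sending $g$ to the
evaluation $f\mapsto f(g)$ is an isomorphism.
\end{enumerate}
\end{definition}

A reflexive group is torsion-free, its functionals separate its elements,
and its dual is reflexive. The classical ways of producing such groups stop
at a large cardinal.

\begin{definition}
\label{0.2}
\leavevmode
\begin{enumerate}
\item[(a)] A cardinal is $\omega$-measurable \when\ it carries a countably
complete non-principal ultrafilter.
\item[(b)] An uncountable cardinal $\mu$ is measurable \when\ it carries a
$\mu$-complete non-principal ultrafilter. The least one, if there is any,
is denoted by $\mu_{\rm first}$.
\end{enumerate}
\end{definition}

Measurable cardinals are strongly inaccessible, and the $\omega$-measurable
cardinals are exactly those $\ge\mu_{\rm first}$; see
\cite[Chapter 10]{Je}. We write $A^{(I)}$ and $A^I$ for the direct sum and
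the direct product of copies of $A$ indexed by $I$. The only results on
groups that we quote are the following; see \cite{Sp} and
\cite[Chapter III]{EM02}.

\begin{fact}
\label{0.3}
1) {\rm (Specker)} If $u$ is countable and $h\in(\bbZ^u)^*$, \then\ $h$
vanishes on all but finitely many of the unit vectors $e_\alpha$, and
$h(z)=\sum_{\alpha\in u}z_\alpha h(e_\alpha)$ for every $z\in\bbZ^u$.

\noindent
2) {\rm ({\L}o\'s)} If $|I|$ is not $\omega$-measurable and $A_\alpha$ is
reflexive for $\alpha\in I$, \then\ $\bigoplus_{\alpha\in I}A_\alpha$ is
reflexive, with dual $\prod_{\alpha\in I}A_\alpha^*$.
\end{fact}

For $\omega$-measurable $\lambda$ the free group $\bbZ^{(\lambda)}$ is not
reflexive, and Eklof and Mekler \cite{EM90}, \cite{EM02} asked whether any
reflexive group has $\omega$-measurable cardinality. Shelah \cite{Sh904}
gave a positive answer by constructing one of cardinality
$\mu_{\rm first}$, and he proposed:

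\begin{conjecture}[{\cite[0.6]{Sh904}}]
\label{0.4}
The cardinalities of reflexive abelian groups are unbounded.
\end{conjecture}

Shelah's groups consist of the members of $\bbZ^\lambda$ whose support lies
in a given ideal. To find a suitable ideal he uses a principle
$\circledast_{\lambda,\mu}$, which asks for two families of countably
infinite subsets of $\lambda$, each member of one almost disjoint from each
member of the other, such that every set of size $\mu$ has infinite
intersection with a member of each family. For $\lambda=\mu=\mu_{\rm first}$
he derives this from two disjoint stationary sets. He obtains it for all
$\lambda$ under additional hypotheses: instances of square together with
cardinal arithmetic (through \cite{GJS}), or assumptions of pcf type. As far
as we know, the conjecture has remained open in ZFC.

We prove it in Theorem \ref{1.1}, and in Theorem \ref{2.1} we obtain the
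whole range: \emph{for every infinite cardinal $\lambda$ there is a
reflexive group of cardinality exactly $\lambda$}. In Theorem \ref{3.1} we
determine how large the dual of such a group can be when
$\lambda\ge\mu_{\rm first}$.

The new step is to replace the coordinate group $\bbZ$ by the polynomial
ring $\bbZ[t_0,t_1,\ldots]$, and to restrict the values of a vector instead
of its support. The restriction is divisibility by the polynomials $1-2t_i$,
with bounded degree in $t_i$. It is invariant under all permutations of the
coordinates, so no combinatorics on $\lambda$ is needed.

The surrounding framework is not new. Our reflexivity criterion \ref{1.4} is
a vector-valued form of Shelah's \cite[1.6]{Sh904}, and the operation $\perp$
imitates the dual of a sequence space in the sense of K\"othe and Toeplitz
\cite{KT}. In \S3 we use an analogue of Grothendieck's double limit
criterion \cite{Gr}, followed by a count modelled on the count of types in
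the absence of the order property \cite[Chapter I]{Sh90}.

\section{Arbitrarily large reflexive groups}

\begin{theorem}
\label{1.1}
1) If $\lambda$ is an infinite cardinal, \then\ there is a reflexive group
$G$ with $\bbZ^{(\lambda)}\subseteq G\subseteq\bbZ^\lambda$ and
$|G|=|G^*|=\lambda^{\aleph_0}$.

\noindent
2) If $\langle A_\alpha:\alpha\in I\rangle$ is a family of reflexive groups
indexed by any set, \then\ some reflexive group has every $A_\alpha$ as a
direct summand.
\end{theorem}

\begin{PROOF}{\ref{1.1}}
Part (2) is Claim \ref{1.7}(4) below. For part (1) take the group
$L(\lambda)$ of Definition \ref{1.5}. It is reflexive by \ref{1.7}(4), and
the cardinalities are computed in \ref{1.8}. Listing the coefficients of
polynomials places it between $\bbZ^{(\lambda\times M)}$ and
$\bbZ^{\lambda\times M}$, where $M$ is the countable set of monomials.
\end{PROOF}

\begin{convention}
\label{1.2}
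In \ref{1.3} and \ref{1.4}, $\langle B_\alpha:\alpha\in I\rangle$ is a
family of reflexive groups, $P=\prod_{\alpha\in I}B_\alpha$ and
$P'=\prod_{\alpha\in I}B^*_\alpha$. We identify $B_\alpha^{**}$ with
$B_\alpha$, so $P$ and $P'$ play symmetric roles. A vector defined on a
subset of $I$ is extended by zeros.
\end{convention}

\begin{definition}
\label{1.3}
1) For $x$ in $P$ or in $P'$ let $\supp(x)=\{\alpha\in I:x_\alpha\ne0\}$.

\noindent
2) For $x\in P$ and $y\in P'$ we write $x\perp y$ \when\
$y_\alpha(x_\alpha)=0$ for all but finitely many $\alpha$. In this case let
$\langle x,y\rangle=\sum_{\alpha\in I}y_\alpha(x_\alpha)$.

\noindent
3) For $X\subseteq P$ let
$X^\perp=\{y\in P':x\perp y\text{ for all }x\in X\}$. For $Y\subseteq P'$
define $Y^\perp\subseteq P$ in the same way.

\noindent
4) A subgroup $G$ of $P$ (or of $P'$) is solid \when\ it contains all
vectors of finite support, and
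$zx:=\langle z_\alpha x_\alpha:\alpha\in I\rangle\in G$ for all $x\in G$ and
$z\in\bbZ^I$.
\end{definition}

Note that $X^\perp$ is always a solid subgroup and that
$X\subseteq X^{\perp\perp}$.

\begin{claim}
\label{1.4}
Let $G\subseteq P$ be a solid subgroup whose members have countable support.

\noindent
1) The map $y\mapsto\langle-,y\rangle$ is an isomorphism from $G^\perp$ onto
$G^*$.

\noindent
2) If in addition $G=G^{\perp\perp}$ and the members of $G^\perp$ have
countable support, \then\ $G$ is reflexive.
\end{claim}

\begin{PROOF}{\ref{1.4}}
1) The map is a homomorphism, and it is injective because $G$ contains each
$B_\alpha$. Given $f\in G^*$, put $y_\alpha=f\rest B_\alpha$. Let $x\in G$
and $u=\supp(x)$. As $G$ is solid, $h(z)=f(zx)$ defines a functional on
$\bbZ^u$, and $h(e_\alpha)=y_\alpha(x_\alpha)$. By \ref{0.3}(1) we have
$x\perp y$ and $f(x)=h(1,1,\ldots)=\langle x,y\rangle$. Thus $y\in G^\perp$
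and $y$ is mapped to $f$.

\noindent
2) Identify $G^*$ with $G^\perp$ by part (1). The canonical map
$G\to G^{**}$ becomes $x\mapsto\langle x,-\rangle$. By part (1) for the
solid subgroup $G^\perp$ of $P'$, this formula defines an isomorphism from
$G^{\perp\perp}=G$ onto $(G^\perp)^*$.
\end{PROOF}

\begin{definition}
\label{1.5}
Let $\bar t=\langle t_i:i<\omega\rangle$ be commuting variables, let $M$ be
the set of monomials in them, and let $p_i=1-2t_i$.

\noindent
1) For a group $A$ let $A[\bar t]=\bigoplus_{q\in M}Aq$ be the
$\bbZ[\bar t]$-module of polynomials with coefficients in $A$. For
$i,n<\omega$ let
\[
K_{i,n}(A)=\{p_ic:\ c\in A[\bar t]\text{ and every monomial of $c$ has
$t_i$-degree}<n\}.
\]
These subgroups increase with $n$, and their union is
$K_i(A):=p_iA[\bar t]$.

\noindent
2) For a family $\bar A=\langle A_\alpha:\alpha\in I\rangle$ of groups,
$L(\bar A)$ is the set of $x\in\prod_{\alpha\in I}A_\alpha[\bar t]$ such
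that:
\begin{enumerate}
\item[$(*)$] for every $i<\omega$ there is $n<\omega$ such that
$x_\alpha\in K_{i,n}(A_\alpha)$ for all but finitely many $\alpha\in I$.
\end{enumerate}

\noindent
3) If $A_\alpha=\bbZ$ for all $\alpha\in I$, we write $L(I)$ for
$L(\bar A)$.
\end{definition}

The construction rests on the contrast between parts (2) and (4) of the next
claim: many functionals vanish on $K_{i,n}(A)$, but only the zero functional
vanishes on $K_i(A)$.

\begin{claim}
\label{1.6}
Let $A$ be reflexive and $b\in A[\bar t]$.
\begin{enumerate}
\item $A[\bar t]$ is reflexive.
\item If $b\notin K_{i,n}(A)$, \then\ some $f\in A[\bar t]^*$ vanishes on
$K_{i,n}(A)$ and has $f(b)\ne0$.
\item If $b\ne0$, \then\ $b\in K_i(A)$ for only finitely many $i$.
\item If $f\in A[\bar t]^*$, $f(b)\ne0$ and $i<\omega$, \then\
$f(p_it_i^mb)\ne0$ for some $m<\omega$.
\end{enumerate}
\end{claim}

\begin{PROOF}{\ref{1.6}}
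1) It is a countable direct sum of copies of $A$, so \ref{0.3}(2) applies.

\noindent
2) Since $p_it_i^k=t_i^k-2t_i^{k+1}$, the set
$\{p_it_i^k:k<n\}\cup\{t_i^k:k\ge n\}$ is a basis of the group $\bbZ[t_i]$.
Tensoring with the group of members of $A[\bar t]$ in which $t_i$ does not
occur, we get
\[
A[\bar t]=K_{i,n}(A)\oplus t_i^nA[\bar t].
\]
Let $\pi$ be the projection onto the second summand, so $\pi(b)\ne0$. By
part (1) there is $g\in A[\bar t]^*$ with $g(\pi(b))\ne0$. Take
$f=g\circ\pi$.

\noindent
3) Suppose $b=p_ic$, and let $d$ be the $t_i$-degree of $c$. The coefficient
of $t_i^{d+1}$ in $b$ is $-2$ times the coefficient of $t_i^d$ in $c$. It is
non-zero, as $A$ is torsion-free. So $t_i$ is one of the finitely many
variables occurring in $b$.

\noindent
4) Otherwise $f(t_i^mb)=2f(t_i^{m+1}b)$ for all $m$. Then the non-zero
integer $f(b)$ is divisible by every power of $2$, which is impossible.
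\end{PROOF}

\begin{claim}
\label{1.7}
Let $\bar A=\langle A_\alpha:\alpha\in I\rangle$ be a family of reflexive
groups, let $B_\alpha=A_\alpha[\bar t]$ and let $L=L(\bar A)$. \Then:
\begin{enumerate}
\item $L$ is a solid subgroup of $P$ and its members have countable support;
\item $L=L^{\perp\perp}$;
\item the members of $L^\perp$ have countable support;
\item $L$ is reflexive, $L^*\cong L^\perp$, and each $A_\alpha$ is a direct
summand of $L$.
\end{enumerate}
\end{claim}

\begin{PROOF}{\ref{1.7}}
1) $L$ is a solid subgroup because the $K_{i,n}(A_\alpha)$ are subgroups
increasing with $n$. If $x\in L$, then by \ref{1.6}(3)
\[
\supp(x)\subseteq\bigcup_{i<\omega}\{\alpha:x_\alpha\notin K_i(A_\alpha)\},
\]
and each set in this union is finite.

\mn
2) We first note:
\begin{enumerate}
\item[$\odot$] if $i<\omega$, the indices $\alpha_n\in I$ for $n<\omega$ are
distinct, $y\in P'$ has support included in $\{\alpha_n:n<\omega\}$, and
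$y_{\alpha_n}$ vanishes on $K_{i,n}(A_{\alpha_n})$ for each $n$, \then\
$y\in L^\perp$.
\end{enumerate}
Indeed, given $x\in L$, choose $m$ with $x_\alpha\in K_{i,m}(A_\alpha)$ for
all but finitely many $\alpha$. For all large $n$ we have
$x_{\alpha_n}\in K_{i,m}(A_{\alpha_n})\subseteq K_{i,n}(A_{\alpha_n})$, so
$y_{\alpha_n}(x_{\alpha_n})=0$.

Now let $x\in P\setminus L$. There is $i$ such that
$\{\alpha:x_\alpha\notin K_{i,n}(A_\alpha)\}$ is infinite for every $n$.
Choose distinct $\alpha_n$ with $x_{\alpha_n}\notin K_{i,n}(A_{\alpha_n})$.
By \ref{1.6}(2) choose $y_{\alpha_n}$ vanishing on $K_{i,n}(A_{\alpha_n})$
but not on $x_{\alpha_n}$, and let $y$ be zero elsewhere. Then $y\in L^\perp$
by $\odot$, while $x\perp y$ fails. Hence $x\notin L^{\perp\perp}$.

\mn
3) Let $y\in P'$ have uncountable support. We shall find $x\in L$ for which
$x\perp y$ fails.

For each $\alpha\in\supp(y)$ there are $a_\alpha\in A_\alpha$ and a monomial
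$q$ with $y_\alpha(a_\alpha q)\ne0$. As $M$ is countable, one monomial $q_0$
serves for all $\alpha$ in some uncountable $U_0\subseteq\supp(y)$. By
recursion on $k$ we choose uncountable sets
$U_0\supseteq U_1\supseteq\cdots$ and natural numbers $m_0,m_1,\ldots$ so
that
\begin{equation}
\label{eq1}
y_\alpha(a_\alpha q_k)\ne0\ \text{ for all }\alpha\in U_k,\qquad
\text{where }q_k=q_0\prod_{j<k}p_jt_j^{m_j}.
\end{equation}
Suppose $U_k$ and $q_k$ are given. By \ref{1.6}(4), for each $\alpha\in U_k$
there is $m$ with $y_\alpha(p_kt_k^ma_\alpha q_k)\ne0$. One value $m_k$
serves for all $\alpha$ in some uncountable $U_{k+1}\subseteq U_k$, and this
completes the step.

Choose distinct $\alpha_k\in U_k$. Let $x_{\alpha_k}=a_{\alpha_k}q_k$, and
let $x$ be zero elsewhere. Fix $i$, and let $d_i$ be the $t_i$-degree of
$q_0$. For every $k>i$ the polynomial $q_k$ is $p_i$ times a polynomial of
$t_i$-degree $d_i+m_i$, a number which does not depend on $k$. So
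$x_{\alpha_k}\in K_{i,d_i+m_i+1}(A_{\alpha_k})$ for all $k>i$. As $i$ was
arbitrary, $x\in L$. But $y_{\alpha_k}(x_{\alpha_k})\ne0$ for all $k$, by
\eqref{eq1}.

\mn
4) The groups $B_\alpha$ are reflexive by \ref{1.6}(1), so the first two
assertions follow from parts (1)--(3) and \ref{1.4}. Finally $L$ contains
$A_\alpha\subseteq B_\alpha$, and the map sending $x$ to the constant term
of $x_\alpha$ is a projection of $L$ onto $A_\alpha$.
\end{PROOF}

\begin{claim}
\label{1.8}
If $|I|=\lambda$ is infinite, \then\ $|L(I)|=|L(I)^*|=\lambda^{\aleph_0}$.
\end{claim}

\begin{PROOF}{\ref{1.8}}
The groups $\bbZ[\bar t]$ and $\bbZ[\bar t]^*$ have cardinality at most
$2^{\aleph_0}$, so by \ref{1.7}(1),(3) both $L(I)$ and $L(I)^\perp$ have
cardinality at most $\lambda^{\aleph_0}$.

For the reverse inequalities it suffices to show that every countably
infinite set $u=\{\alpha_k:k<\omega\}\subseteq I$, listed without
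repetitions, is the support of a member of $L(I)$ and of a member of
$L(I)^\perp$. For the first take $x_{\alpha_k}=\prod_{j<k}p_j$, which
belongs to $K_{i,1}(\bbZ)$ whenever $k>i$. For the second, as
$1\notin K_0(\bbZ)$, by \ref{1.6}(2) there is a non-zero $y_{\alpha_k}$
vanishing on $K_{0,k}(\bbZ)$; now use $\odot$ from the proof of \ref{1.7}.
\end{PROOF}

\begin{remark}
\label{1.9}
If $\lambda=\lambda^{\aleph_0}$, then $L(\lambda)\oplus L(\lambda)^*$ is a
reflexive group of cardinality $\lambda$ which is isomorphic to its dual.
\end{remark}

\section{A reflexive group of each cardinality}

Theorem \ref{1.1} misses the cardinals of cofinality $\aleph_0$. If the
singular cardinal hypothesis fails, it may also miss regular cardinals above
the continuum. We now treat all of these together.

\begin{theorem}
\label{2.1}
If $\lambda$ is an infinite cardinal, \then\ there is a reflexive group
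$G\subseteq\bbZ^\lambda$ of cardinality $\lambda$. When
$\lambda\ge2^{\aleph_0}$ we may also require $|G^*|=\lambda^{\aleph_0}$.
\end{theorem}

\begin{PROOF}{\ref{2.1}}
If $\lambda<2^{\aleph_0}$, then $\lambda$ is not $\omega$-measurable and
$\bbZ^{(\lambda)}$ will do. If $\lambda=\lambda^{\aleph_0}$, use
\ref{1.1}(1). In the remaining case
$2^{\aleph_0}\le\lambda<\lambda^{\aleph_0}$, use Claim \ref{2.6} below.
\end{PROOF}

\begin{convention}
\label{2.2}
For the rest of this section $2^{\aleph_0}\le\lambda<\lambda^{\aleph_0}$.
\end{convention}

\begin{claim}
\label{2.3}
There is an increasing sequence $\langle\nu_n:n<\omega\rangle$ of infinite
cardinals such that $\nu_n^{\aleph_0}\le\lambda$ for all $n$ and
$|\prod_{n<\omega}\nu_n|=\lambda^{\aleph_0}$.
\end{claim}

\begin{PROOF}{\ref{2.3}}
Let $\nu$ be the least cardinal with $\nu^{\aleph_0}>\lambda$. Then
$2^{\aleph_0}<\nu\le\lambda$ and $\nu^{\aleph_0}=\lambda^{\aleph_0}$. If
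$\cf(\nu)>\aleph_0$, every function from $\omega$ to $\nu$ is bounded, and
so $\nu^{\aleph_0}\le\sum_{\gamma<\nu}|\gamma|^{\aleph_0}\le\lambda$, a
contradiction. Hence $\nu$ is the supremum of an increasing sequence of
infinite cardinals $\nu_n<\nu$, $n<\omega$. Their product has cardinality
$\nu^{\aleph_0}$ (see \cite[Lemma 5.9]{Je}), and
$\nu_n^{\aleph_0}\le\lambda$ by the minimality of $\nu$.
\end{PROOF}

\begin{definition}
\label{2.4}
Fix $\langle\nu_n:n<\omega\rangle$ as in \ref{2.3}, and a set
$\Lambda\subseteq\prod_{n<\omega}\nu_n$ of cardinality $\lambda$.
\begin{enumerate}
\item[(a)] $T$ is the tree $\bigcup_{n<\omega}T_n$, with levels
$T_n=\prod_{k<n}\nu_k$. For $\eta\in\prod_{n<\omega}\nu_n$ let
$\br(\eta)=\{\eta\rest n:n<\omega\}$.
\item[(b)] $J$ is the ideal on $T$ generated by the levels $T_n$ and the
branches $\br(\eta)$ with $\eta\in\Lambda$.
\item[(c)] $G_\Lambda$ is the set of $x\in\bbZ[\bar t]^T$ such that
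$\supp(x)\in J$ and $x\rest T_n\in L(T_n)$ for every $n$.
\end{enumerate}
\end{definition}

\begin{claim}
\label{2.5}
If $u\subseteq T$ and $u\notin J$, \then\ some infinite $v\subseteq u$ has
finite intersection with every member of $J$.
\end{claim}

\begin{PROOF}{\ref{2.5}}
It suffices to make $v$ almost disjoint from the generators of $J$. Let
$\Lambda_u=\{\eta\in\Lambda:u\cap\br(\eta)\text{ is infinite}\}$.

\sn
\underline{Case 1}: $\Lambda_u$ is finite.

The set $u\setminus\bigcup\{\br(\eta):\eta\in\Lambda_u\}$ is not in $J$, so
it meets infinitely many levels. Let $v$ consist of one of its elements from
each level that it meets. Then $v\cap\br(\eta)$ is empty for
$\eta\in\Lambda_u$ and finite for $\eta\in\Lambda\setminus\Lambda_u$.

\sn
\underline{Case 2}: $\Lambda_u$ is infinite.

Give $\prod_n\nu_n$ the product of the discrete topologies. An infinite
subset of a Hausdorff space has an infinite discrete subset. So there are
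$\eta_k\in\Lambda_u$ and $n_k<\omega$, for $k<\omega$, such that
$\eta_j\rest n_k\ne\eta_k\rest n_k$ whenever $j\ne k$. Choose
$s_k\in u\cap\br(\eta_k)$ of length at least $n_k$, with the lengths
strictly increasing. For $j\ne k$ the node $s_k$ is not an initial segment
of $\eta_j$, hence not of $s_j$. Thus $v=\{s_k:k<\omega\}$ meets each branch
and each level at most once.
\end{PROOF}

\begin{claim}
\label{2.6}
The group $G=G_\Lambda$ is reflexive, it embeds in $\bbZ^\lambda$, and
$|G|=\lambda$, $|G^*|=\lambda^{\aleph_0}$.
\end{claim}

\begin{PROOF}{\ref{2.6}}
We apply \ref{1.4} with $I=T$ and $B_s=\bbZ[\bar t]$ for $s\in T$. By
\ref{1.7}(1), $G$ is a solid subgroup and its members have countable
support. Each $L(T_n)$ is included in $G$. So if $y\in G^\perp$, then
$y\rest T_n\in L(T_n)^\perp$ for every $n$, and $y$ has countable support by
\ref{1.7}(3).

To see that $G=G^{\perp\perp}$, let $x\in\bbZ[\bar t]^T\setminus G$. We need
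$y\in G^\perp$ for which $x\perp y$ fails. If $x\rest T_n\notin L(T_n)$ for
some $n$, then \ref{1.7}(2) gives such a $y$ in
$L(T_n)^\perp\subseteq G^\perp$. Otherwise $\supp(x)\notin J$. Take
$v\subseteq\supp(x)$ as in \ref{2.5}, and choose $y$ with support $v$ and
$y_s(x_s)\ne0$ for all $s\in v$. The support of any member of $G$ meets $v$
in a finite set, so $y\in G^\perp$, as required.

Hence $G$ is reflexive and $G^*\cong G^\perp$. Also
$G\subseteq\bbZ^{T\times M}$ and $|T\times M|\le\lambda$.

A member of $G$ is specified by finitely many levels, finitely many branches
from $\Lambda$, and its restrictions to these. On a level $T_n$ there are at
most $\nu_n^{\aleph_0}\le\lambda$ possible restrictions, and on a branch at
most $2^{\aleph_0}\le\lambda$. So $|G|\le\lambda$. The characteristic
function of $\br(\eta)$ belongs to $G$ for each $\eta\in\Lambda$, so
$|G|=\lambda$.

Finally $|G^\perp|\le\lambda^{\aleph_0}$, since supports are countable. For
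$\eta\in\prod_n\nu_n$ the set
\[
v_\eta=\{(\eta\rest n)^\frown\langle\eta(n)+1\rangle:n<\omega\}
\]
meets each branch and each level at most once. So every $y$ with support
$v_\eta$ belongs to $G^\perp$. Distinct $\eta$ give distinct sets $v_\eta$,
hence $|G^\perp|=\lambda^{\aleph_0}$.
\end{PROOF}

\section{The cardinality of the dual}

Below the first measurable, a reflexive group of cardinality $\lambda$ can
have a dual of cardinality $2^\lambda$. In contrast, the groups constructed
in \cite[1.7]{Sh904} satisfy $|G|+|G^*|\le\lambda^{<\mu_{\rm first}}$, and
ours have small duals too. We show that above the first measurable this is
unavoidable.

\begin{theorem}
\label{3.1}
Assume $\lambda\ge\mu=\mu_{\rm first}$.

\noindent
1) If $G$ is reflexive and $|G|=\lambda$, \then\ $|G^*|\le\lambda^{<\mu}$.

\noindent
2) Equality holds for some reflexive $G$ of cardinality $\lambda$.
\end{theorem}

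The proof uses two claims. Fix a $\mu$-complete non-principal ultrafilter
$D$ on $\mu$. A sequence $\langle n_\alpha:\alpha<\mu\rangle$ of integers is
constant on a set in $D$, and we denote this constant value by
$\lim_\alpha n_\alpha$. The operation $\lim$ is additive.

\begin{claim}
\label{3.2}
If $G$ is reflexive, and $g_\alpha\in G$, $f_\alpha\in G^*$ for
$\alpha<\mu$, \then
\[
\lim\nolimits_\alpha\lim\nolimits_\beta f_\beta(g_\alpha)=
\lim\nolimits_\beta\lim\nolimits_\alpha f_\beta(g_\alpha).
\]
\end{claim}

\begin{PROOF}{\ref{3.2}}
The formula $f(x)=\lim_\beta f_\beta(x)$ defines $f\in G^*$. The map
$h\mapsto\lim_\alpha h(g_\alpha)$ is a functional on $G^*$, so it is
evaluation at some $g\in G$. The left side is $\lim_\alpha f(g_\alpha)=f(g)$,
and the right side is $\lim_\beta f_\beta(g)=f(g)$.
\end{PROOF}

The second claim is a known piece of cardinal arithmetic; we include the
argument.

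\begin{claim}
\label{3.3}
If $\lambda\ge\mu$, \then\ $\lambda^{<\mu}=\lambda^\theta$ for all
sufficiently large cardinals $\theta<\mu$.
\end{claim}

\begin{PROOF}{\ref{3.3}}
For infinite $\theta<\mu$ let $\rho_\theta$ be the least cardinal whose
$\theta$-th power is at least $\lambda$. As $\mu$ is inaccessible,
$\mu\le\rho_\theta\le\lambda$. The sequence of the $\rho_\theta$ is
non-increasing, so it has a constant value $\rho$ for large $\theta$. For
such $\theta$ we have $\lambda^\theta=\rho^\theta$. Also
$\sigma^\theta<\rho$ for all $\sigma<\rho$, since otherwise
$\sigma^\theta\ge\rho^\theta\ge\lambda$. Therefore $\rho^\theta=\rho$ if
$\theta<\cf(\rho)$, and $\rho^\theta=\rho^{\cf(\rho)}$ if
$\theta\ge\cf(\rho)$; see \cite[Theorem 5.20]{Je}. So $\lambda^\theta$ is
eventually constant as $\theta$ tends to $\mu$.
\end{PROOF}

\begin{PROOF}[Proof of Theorem \ref{3.1}]{\ref{3.1}}
1) Let $\chi=\lambda^{<\mu}$; by \ref{3.3}, $\chi^{<\mu}=\chi$. There are at
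most $\chi$ functions into $\bbZ$ whose domain is a subset of $G$ of
cardinality $<\mu$. So we can choose $H\subseteq G^*$ with $|H|\le\chi$ such
that, for every $f\in G^*$ and every $X\subseteq G$ with $|X|<\mu$, some
member of $H$ agrees with $f$ on $X$. For $F\subseteq H$ let $N(F)$ be the
subgroup of $G$ on which all members of $F$ vanish. We shall prove:
\begin{enumerate}
\item[$\otimes$] every $f\in G^*$ vanishes on $N(F)$ for some
$F\subseteq H$ with $|F|<\mu$.
\end{enumerate}
Suppose $f$ is a counterexample. By recursion on $\alpha<\mu$ choose first
$g_\alpha\in N(\{f_\beta:\beta<\alpha\})$ with $f(g_\alpha)\ne0$, and then
$f_\alpha\in H$ agreeing with $f$ on $\{g_\beta:\beta\le\alpha\}$. Thus
\[
f_\beta(g_\alpha)=0\ \text{ if }\beta<\alpha,\qquad
f_\beta(g_\alpha)=f(g_\alpha)\ne0\ \text{ if }\beta\ge\alpha.
\]
So $\lim_\beta\lim_\alpha f_\beta(g_\alpha)=0$, whereas
$\lim_\alpha\lim_\beta f_\beta(g_\alpha)=\lim_\alpha f(g_\alpha)\ne0$. This
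contradicts \ref{3.2} and proves $\otimes$.

If $|F|<\mu$, then $G/N(F)$ embeds in $\bbZ^F$. As $\mu$ is inaccessible,
this quotient and its dual have cardinality $<\mu$. By $\otimes$ we conclude
that $|G^*|\le\chi^{<\mu}\cdot\mu=\chi$.

\mn
2) By \ref{3.3} choose an infinite $\theta<\mu$ with
$\lambda^\theta=\lambda^{<\mu}$. By \ref{2.1} choose a reflexive $A$ with
$|A|=\lambda$ and $|A^*|=\lambda^{\aleph_0}$. By \ref{0.3}(2) the group
$G=A^{(\theta)}$ is reflexive. It has cardinality $\lambda$, and its dual
$(A^*)^\theta$ has cardinality $\lambda^\theta$.
\end{PROOF}

The next claim shows that in Theorem \ref{2.1} we cannot always require
$|G^*|=\lambda$, even for large $\lambda$.

\begin{claim}
\label{3.4}
If $\lambda>\cf(\lambda)=\aleph_0$ is a strong limit cardinal, \then\ no
reflexive group $G$ has $|G|=|G^*|=\lambda$.
\end{claim}

\begin{PROOF}{\ref{3.4}}
Suppose $G$ is such a group. Write $G^*$ as the union of an increasing
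sequence of subgroups $H_n$ of cardinality $<\lambda$, with $H_0=0$. Let
$G_n$ be the subgroup of $G$ on which all members of $H_n$ vanish. Then
$G=G_0\supseteq G_1\supseteq\cdots$ and $\bigcap_nG_n=0$. Let
$R_n\subseteq G_n$ be a set of representatives for $G_n/G_{n+1}$. As
$G/G_{n+1}$ embeds in $\bbZ^{H_{n+1}}$, we have $|R_n|<\lambda$.

Each $g\in G$ determines a unique sequence
$\langle r_n:n<\omega\rangle\in\prod_nR_n$ such that
$g-(r_0+\cdots+r_n)\in G_{n+1}$ for all $n$. Distinct elements give distinct
sequences, since $\bigcap_nG_n=0$. Moreover every sequence arises: the sum
$\sum_nh(r_n)$ is finite for each $h\in G^*$, so it defines a functional on
$G^*$, and this functional is evaluation at the required $g$.

Hence $\lambda=\prod_n|R_n|$. If $\sup_n|R_n|<\lambda$, this product is
smaller than $\lambda$, because $\lambda$ is strong limit. Otherwise some
strictly increasing subsequence of the $|R_n|$ has supremum $\lambda$, and
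the product is larger than $\lambda$ by K\"onig's theorem. Either way we
have a contradiction.
\end{PROOF}

\begin{conclusion}
\label{3.5}
Assume {\rm GCH}, and let $\aleph_0<\lambda\le\kappa$ be cardinals. There is
a reflexive group $G$ with $|G|=\lambda$ and $|G^*|=\kappa$ if and only if
one of the following holds:
\begin{enumerate}
\item[(a)] $\kappa=\lambda$ and $\cf(\lambda)>\aleph_0$;
\item[(b)] $\kappa=\lambda^+$ and $\cf(\lambda)$ is not $\omega$-measurable.
\end{enumerate}
\end{conclusion}

\begin{PROOF}{\ref{3.5}}
Let $G$ be such a group, so $\kappa\le2^\lambda=\lambda^+$. If
$\kappa=\lambda$, then $\cf(\lambda)>\aleph_0$ by \ref{3.4}. If
$\cf(\lambda)$ is $\omega$-measurable, then
$\lambda^{<\mu_{\rm first}}=\lambda$, and so $\kappa=\lambda$ by
\ref{3.1}(1). Thus (a) or (b) holds.

Conversely, by \ref{2.1} choose a reflexive $A$ with $|A|=\lambda$ and
$|A^*|=\lambda^{\aleph_0}$. In case (a) take $G=A$. In case (b) take
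$G=A^{(\cf(\lambda))}$. It is reflexive by \ref{0.3}(2), and its dual has
cardinality $\lambda^{\cf(\lambda)}=\lambda^+$.
\end{PROOF}

Pairs with $\kappa<\lambda$ are covered by passing from $G$ to $G^*$.

\begin{discussion}
\label{3.6}
1) Our proof avoids Shelah's principle $\circledast_{\lambda,\mu}$. It does
not decide whether $\circledast_{\lambda,\mu_{\rm first}}$ holds for all
$\lambda\ge\mu_{\rm first}$ in ZFC.

\noindent
2) Without GCH we have not determined all the pairs $(|G|,|G^*|)$. For
instance, for $\lambda\ge2^{\aleph_0}$ we do not know whether a reflexive
group with $|G|=|G^*|=\lambda$ can exist when $\lambda<\lambda^{\aleph_0}$.
Claim \ref{3.4} excludes this for strong limit $\lambda$.
\end{discussion}

\begin{thebibliography}{EM02}

\bibitem[EM90]{EM90}
P.~C. Eklof and A.~H. Mekler,
\emph{Almost free modules: set-theoretic methods},
North-Holland, Amsterdam, 1990.

\bibitem[EM02]{EM02}
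P.~C. Eklof and A.~H. Mekler,
\emph{Almost free modules: set-theoretic methods}, revised edition,
North-Holland, Amsterdam, 2002.

\bibitem[GJS]{GJS}
M.~Goldstern, H.~Judah and S.~Shelah,
\emph{Saturated families},
Proc. Amer. Math. Soc. \textbf{111} (1991), 1095--1104.

\bibitem[Gr]{Gr}
A.~Grothendieck,
\emph{Crit\`eres de compacit\'e dans les espaces fonctionnels g\'en\'eraux},
Amer. J. Math. \textbf{74} (1952), 168--186.

\bibitem[Je]{Je}
T.~Jech,
\emph{Set theory}, third millennium edition, Springer, Berlin, 2003.

\bibitem[KT]{KT}
G.~K\"othe and O.~Toeplitz,
\emph{Lineare R\"aume mit unendlich vielen Koordinaten und Ringe unendlicher
Matrizen},
J. Reine Angew. Math. \textbf{171} (1934), 193--226.

\bibitem[Sh90]{Sh90}
S.~Shelah,
\emph{Classification theory and the number of non-isomorphic models},
second edition, North-Holland, Amsterdam, 1990.

\bibitem[Sh10]{Sh904}
S.~Shelah,
\emph{Reflexive abelian groups and measurable cardinals and full MAD
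families},
Algebra Universalis \textbf{63} (2010), 351--366.
Statement numbers refer to arXiv:math/0703493.

\bibitem[Sp]{Sp}
E.~Specker,
\emph{Additive Gruppen von Folgen ganzer Zahlen},
Portugaliae Math. \textbf{9} (1950), 131--140.

\end{thebibliography}

\end{document}
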